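\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[utf8]{inputenc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\DD}{\mathfrak{D}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{The complexity of computing the endomorphisms of a Jacobian}
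\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes $\End_{\Kb}(J)$, with its Galois action, for the Jacobian $J$ of a curve over a number field $K$. When $K$ and the equation of the curve have bounded degree, for instance for genus-2 curves over $\Q$, its running time is almost linear in the length $n$ of the input. When the genus $g$ is allowed to grow, we determine the algebra $\End_K(J)\otimes\Q$ in time $n^{O(\sqrt g)}$, and in polynomial time if $J$ is isotypic. All results are unconditional.
\end{abstract}

\section{Introduction}

Let $C$ be a curve of genus $g\ge2$ over a number field $K\subset\CC$, and let $J$ be its Jacobian. The endomorphisms of $J$ are easy to guess from a numerical period matrix; the difficulty lies in proving the guess. Lombardo \cite{Lom} showed that $\End_{\Kb}(J)$ can be computed in principle, and gave a practical algorithm in genus 2. Both procedures increase a parameter until an upper and a lower bound meet, and neither comes with a bound on its running time. Here we study how quickly the problem can be solved. The curve is given by a plane equation of degree $d$, possibly singular, and $n$ is the number of bits of the input.

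\begin{theorem}\label{thm:ring}
There is a deterministic algorithm that computes a $\Z$-basis of $\End_{\Kb}(J)$, as a ring of matrices acting on $H_1(C(\CC),\Z)$, together with the action of $\Gal(\Kb/K)$ on it. It uses $g^{O(g^2)}n^{O(1)}$ bit operations. If $d$ and $[K:\Q]$ are bounded, it uses $O(n^{1+\epsilon})$ bit operations for every $\epsilon>0$.
\end{theorem}

The second bound covers all genus-2 curves $y^2=f(x)$ over fields of bounded degree, whatever the type of their endomorphism ring. Up to the $\epsilon$, it is the time needed to read the input. For the algebra $\End^0_K(J)=\End_K(J)\otimes\Q$ we can do much better in terms of the genus. We call $J$ \emph{isotypic} if it is $K$-isogenous to a power of a $K$-simple abelian variety.

\begin{theorem}\label{thm:algebra}
There is a deterministic algorithm that computes structure constants for the $\Q$-algebra $\End^0_K(J)$ in $n^{O(\sqrt g)}$ bit operations. If $J$ is known to be isotypic, $n^{O(1)}$ bit operations suffice. The implied constants are independent of $g$, $d$ and $K$.
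\end{theorem}

One would like to compute $\End_{\Kb}(J)$ in time $n^{O(1)}$ for all curves. We do not achieve this, and remark \ref{rmk:open} explains the obstacle. We also make no claim that our algorithms are practical.

The paper is organized as follows. Section \ref{sect:prelim} collects the algorithms and height estimates that we use. In section \ref{sect:periods} we prove an estimate for linear forms in periods with good dependence on the dimension, and in section \ref{sect:torsion} we compute Galois orbits of torsion points. Theorem \ref{thm:ring} is proved in section \ref{sect:ring}: the endomorphisms are generated by the short integer matrices that commute with Galois modulo all primes up to $g^{O(1)}\log n$. Theorem \ref{thm:algebra} is proved in section \ref{sect:algebra}. There the estimate on periods shows that a numerical computation can only be wrong on a small part of $J$, and torsion points of small degree are used to examine that part.

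We end with a comparison with earlier work. Numerical methods in any genus are developed in \cite{BSZ,CMSV}. In \cite{CMSV} the endomorphisms found are certified by correspondences, and upper bounds come from Frobenius polynomials. Under the Mumford--Tate conjecture, such polynomials recover the centres and dimensions of the simple factors of the geometric endomorphism algebra \cite{CLV,Zyw}. These results do not bound the running time; for such bounds in genus 1 see \cite{CS} and the references there. Theorem \ref{thm:ring} is a quantitative form of the ``day'' half of \cite[\S3]{Lom}, and rests on ideas of Masser and W\"ustholz \cite{MW1,MW2}. For theorem \ref{thm:algebra} the estimates of \cite{Gau,GR1} are not enough, as their constants are at least exponential in the dimension. Our substitute uses Bost's slope method \cite{Bo1}, an extremal subvariety as in \cite{PW,GR1}, and a weighted form of the differentiation argument of \cite{EKL,Nak}. Interpolation of weighted jets, deduced from an inequality for curves, also appears in recent work on irrationality exponents such as \cite{CC}. The idea of finding torsion points from a height bound and a numerical approximation is that of \cite{EC}.

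\section{Preliminaries}\label{sect:prelim}

\subsection{Notation}
The input consists of the minimal polynomial of an algebraic integer $\theta\in\CC$, with $K=\Q(\theta)$, and of an absolutely irreducible $F\in\Z[\theta][x,y]$ of degree $d$. Both are written densely, so $d$, $g$ and $[K:\Q]$ are at most $n$. The curve $C$ is the smooth projective model of $F=0$. Implied constants are effective and absolute, except that when $d$ and $[K:\Q]$ are assumed bounded they may depend on the bounds, and those in front of $n^{1+\epsilon}$ on $\epsilon$. Heights are absolute and logarithmic, and $n_v$ is the normalized local degree of a place $v$. A matrix over $\Q$ or $K$ is \emph{moderate} if its entries have height $n^{O(1)}$.

After a projective change of coordinates with integer entries of size $d^{O(1)}$ and a rescaling of $y$, we may assume that $F$ is monic of degree $d$ in $y$ and that the line at infinity is transverse to the curve. We write $\infty$ for the polar divisor of $x$, which is reduced of degree $d$. We let $\Sigma\subset\CC$ be the set of roots of the discriminant of $F$ with respect to $y$.

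For an abelian variety $A/K$ we denote by $t_A$ its tangent space over $K$, by $\Lambda_A\subset t_A\otimes\CC$ its period lattice, and by $h_F(A)$ its stable Faltings height. We put $\Lambda=\Lambda_J=H_1(C(\CC),\Z)$, and we identify $\Lambda_\R$ with $t_J\otimes\CC$ and $\Lambda/\ell\Lambda$ with $J[\ell]$.

\subsection{Standard algorithms}\label{sect:tools}

\paragraph{Problems in boundedly many variables.} Suppose we are given at most $e$ integer polynomials in a bounded number of variables, of degree at most $e$ and with coefficients of at most $\tau$ bits. One can find an algebraic point in each connected component of the semialgebraic sets they define, and triangulate the compact ones, with $e^{O(1)}$ operations on integers of $e^{O(1)}\tau$ bits \cite{BPR}. These tasks take time $e^{O(1)}\tau^{1+\epsilon}$. So do linear algebra, root isolation and, by fast lattice reduction \cite{NSV}, the factorization of univariate polynomials.

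\paragraph{Riemann--Roch spaces.} Puiseux expansions can be computed in polynomial time \cite{Chi}. Hence so can divisors of functions, the spaces $H^0(C,k\infty)$, and the regular differentials. In particular we can find functions $b_1=1,b_2,\dots,b_d$ and integers $d_1=0<d_2\le\dots\le d_d$ such that, for every $k$, the $x^jb_i$ with $j+d_i\le k$ form a basis of $H^0(C,k\infty)$.

We also use the following height bound \cite{Sch}. Let $\DD$ be a divisor on $C_{\Kb}$ involving at most $k$ points, counted with multiplicity, whose $x$-coordinates have height at most $k$. Then $H^0(C,\DD)$ has a basis of quotients of polynomials in $x,y$ of degree and height $(nk)^{O(1)}$.

\paragraph{Short vectors.} Given a lattice of rank $\rho$ and a bound $B$, take an LLL-reduced basis \cite{LLL} and stop at the last vector whose Gram--Schmidt length is at most $B$. The vectors retained have length at most $2^\rho B$, and the group they generate contains every vector of length at most $B$. We call them the \emph{short vectors for $B$}. Lattice reduction also recovers an algebraic number from an approximation, in time polynomial in bounds for its degree and height \cite{KLL}.

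\paragraph{Algebras.} The simple factors of a semisimple $\Q$-algebra can be found in polynomial time \cite{FR}. In a semisimple $\mathbb{F}_\ell$-algebra, a decomposition of $1$ into primitive orthogonal idempotents can be found in time polynomial in $\ell$ and the dimension \cite{Ron}.

\subsection{Bounded abelian varieties}
A \emph{rational polarization} $H$ of $A/K$ is a positive rational multiple of a polarization defined over $K$. Its Riemann forms give a hermitian norm on $t_A$ at every complex embedding of $K$. We write $\deg_HA$ for the covolume of $\Lambda_A$; this is $h^0(A,L)$ when $H$ comes from a line bundle $L$. Subvarieties and quotients of $A$ carry the restricted and the quotient norms. A vector of $t_A$ is \emph{integral} if it lies in the Lie algebra of the semiabelian model of $A$ over a finite extension of $K$. Homomorphisms preserve integrality.

\begin{definition}
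Let $S\ge2$. A vector of $t_A$ is \emph{$S$-bounded} if it is integral and has norm at most $e^S$ at every embedding. A subspace is $S$-bounded if it is spanned by such vectors. The pair $(A,H)$ is $S$-bounded if:
\begin{enumerate}
\item $\dim A\le S$, $[K:\Q]\le S$, $\deg_HA\le e^S$, and $mH$ is a polarization for some integer $m\le e^S$;
\item at every embedding, all nonzero periods have norm at least $e^{-S}$;
\item $t_A$ is $S$-bounded.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:bounded}
Let $(A,H)$ be $S$-bounded, let $\partial_1,\dots,\partial_q$ be a basis of $t_A$ made of $S$-bounded vectors, and let $z_1,\dots,z_q$ be the dual coordinates.
\begin{enumerate}
\item We have $|h_F(A)|\le S^{O(1)}$.
\item The $z_i$ have norm at most $\exp(S^{O(1)})$ at every embedding. The coordinates of an $S$-bounded vector have height $S^{O(1)}$. Conversely, a vector whose coordinates have height at most $S$ spans an $S^{O(1)}$-bounded subspace.
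\item If $Y\subset A$ is an abelian subvariety over $K$ with $\deg_HY\le e^S$, then $Y$ and $A/Y$ are $S^{O(1)}$-bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
By the definition of $h_F$, the Lie algebra of the semiabelian model, with the norms given by $H$, has normalized Arakelov degree $-h_F(A)-\frac12\log\deg_HA+O(q)$. The element $\partial_1\wedge\dots\wedge\partial_q$ shows that this degree is at least $-S^2$. Together with Bost's lower bound $h_F(A)\ge-O(q)$ (see the appendix of \cite{GR1}), this proves (1).

It follows that every nonzero wedge product $\xi$ of $q$ vectors that are $S$-bounded satisfies $\sum_vn_v\bigl|\log\|\xi\|_v\bigr|\le S^{O(1)}$. Cramer's rule gives the first two claims of (2), and clearing denominators gives the third.

For (3), let $p$ be the orthogonal projector onto $t_Y$ and let $N=\deg_{mH}Y$. Then $Np$ is a multiple of the norm endomorphism of $Y$, hence a homomorphism $A\to Y$. Also, $N(1-p)$ induces a homomorphism $A/Y\to A$ that multiplies norms by $N$. These maps, the inclusion of $Y$ and the projection to $A/Y$ transport all the required properties, and $\deg_H(A/Y)=\deg_HA/\deg_HY$.
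\end{proof}

\subsection{Theorems of Gaudron--R\'emond and of Bost}

\begin{theorem}[{\cite[Th\'eor\`eme 1.4]{GR2}}]\label{thm:isogeny}
If $A$ and $A'$ are $K$-isogenous abelian varieties of dimension $q$, there is a $K$-isogeny $A\to A'$ of degree at most
\[
\left((14q)^{64q^2}[K:\Q]\max(h_F(A),\log[K:\Q],1)^2\right)^{1024q^3}.
\]
\end{theorem}

An ample line bundle $L$ on $A$, rigidified at the origin, has a canonical (cubist) metric at every place \cite{MB}. We give $H^0(A,L)$ the sup norms at the finite places, and the $L^2$ norms for the Haar probability measure at the infinite ones.

\begin{theorem}[Bost \cite{Bo1,Bo2}]\label{thm:bost}
If $L$ is symmetric, then over a finite extension of $K$ the space $H^0(A,L)$ is a semistable hermitian vector bundle of normalized slope $-\frac12h_F(A)+\frac14\log h^0(A,L)+O(\dim A)$.
\end{theorem}

For $h^0(A,L)=1$ this is the key formula of Moret-Bailly; see also \cite{dJS}.

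\begin{lemma}\label{lem:taylor}
In the situation of lemma \ref{lem:bounded}, let $L$ have Riemann form $mH$, with $1\le m\le e^S$. At each place $v$ there is a trivialization of $L$ near $0$, compatible with the rigidification, in which every section $s=\sum c_\alpha z^\alpha$ satisfies
\[
|c_\alpha|_v\le|\alpha!|_v^{-1}\sup\|s\|_v\quad(v\text{ finite}),\qquad |c_\alpha|_v\le e^{2m+2S|\alpha|}\sup\|s\|_v\quad(v\text{ infinite}).
\]
At infinite places the sup norm is at most $\exp(S^{O(1)})$ times the $L^2$ norm.
\end{lemma}
\begin{proof}
At a finite place, use a local generator of the cubist extension of $L$ to the connected semiabelian model. The derivations $\partial_i$ preserve regular functions on this model. At an infinite place, represent $s$ by its canonical theta function $\vartheta$, so that $\|s(z)\|=|\vartheta(z)|e^{-\pi m\|z\|^2/2}$. Then apply Cauchy's inequality on the polydisc of radius $e^{-2S}$. The last claim is the mean value inequality on an embedded ball of radius $e^{-S}/2$ for $mH$, applied to the translates of $s$.
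\end{proof}

\subsection{The Jacobian is bounded}\label{sect:grid}
Draw a rectangular grid in the $x$-plane, so that each point of $\Sigma$ lies in a bounded cell of its own. By root separation we can use $O(d^2)$ segments, with moderate rational endpoints, at distance at least $\exp(-n^{O(1)})$ from $\Sigma$. The inverse image of the grid in $C(\CC)$, the \emph{lifted grid}, is the $1$-skeleton of a cell decomposition. A spanning tree and a disjoint spanning tree of the dual graph give a basis $\gamma_1,\dots,\gamma_{2g}$ of $\Lambda$ made of simple edge cycles. By \S\ref{sect:tools}, this basis and its intersection matrix are computed in time $n^{O(1)}$, and in time $O(n^{1+\epsilon})$ if $d$ and $[K:\Q]$ are bounded.

\begin{lemma}\label{lem:jac}
With its principal polarization $H$, the Jacobian $J$ is $n^{O(1)}$-bounded, and $\|\gamma_i\|\le n^{O(1)}$.
\end{lemma}
\begin{proof}
The norm on $t_J\otimes\CC$ is dual to the norm $\|\omega\|^2=\frac i2\int\omega\wedge\overline\omega$ on regular differentials. Let $\lambda(x)$ be the distance from $x$ to $\Sigma$. The mean value inequality and a direct integration give
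\begin{equation}\label{eq:grid}
|\omega/dx|\le\|\omega\|/\lambda(x),\qquad\int_{\text{grid}}|dx|/\lambda(x)\le n^{O(1)}.
\end{equation}
Hence $\|\gamma_i\|\le n^{O(1)}$. A nonzero period has nonzero intersection number with some $\gamma_i$, so its norm is at least $n^{-O(1)}$. The same argument applies at every embedding of $K$.

Every regular differential can be written $h\,dx/F_y$ with $\deg h\le d-3$. The coefficients of $h$ are linear forms on differentials, and they span $t_J$. They have norm at most $\exp(n^{O(1)})$: indeed \eqref{eq:grid} bounds $h$ on the fibres of $x$ above $d$ moderate integers outside the grid, and we can interpolate.

These linear forms are also integral. Extend $K$ so that $C$ has a regular semistable model $\mathcal C$. Let $\mathcal X$ be the plane projective model defined by $F$, and let $\mathcal C'$ be a regular model dominating both. Then
\[
H^2(\mathbb P^2,\mathcal O(-d))=H^1(\mathcal X,\mathcal O)\longrightarrow H^1(\mathcal C',\mathcal O)=H^1(\mathcal C,\mathcal O)=\operatorname{Lie}\operatorname{Pic}^0(\mathcal C).
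\]
By Serre duality, this map sends the monomial basis of the left-hand side to our linear forms, up to sign.
\end{proof}

We fix $g$ of these linear forms as a basis of $t_J$, and we write matrices in this basis and in $(\gamma_i)$. Since $\Lambda$ has covolume $1$, the norm $H$ and the coordinate norm on $\Lambda_\R$ differ by factors $n^{O(g)}$. By \eqref{eq:grid}, the grid can be cut into $n^{O(1)}$ segments on each of which the Taylor series of $\omega/dx$ converges with ratio $1/2$. The period matrix can therefore be computed to $k$ bits in time $(nk)^{O(1)}$.

\section{Linear forms in periods}\label{sect:periods}

We call a period of $A/K$ \emph{dense} if it is not tangent to any proper abelian subvariety defined over $K$.

\begin{theorem}\label{thm:periods}
There is an absolute constant $c$ with the following property. Let $(A,H)$ and $W\subset t_A$ be $S$-bounded, let $u$ be a dense period with $\|u\|\le1$, and let $P\le e^S$ be a positive integer. If the distance from $u$ to $W\otimes\CC$ is at most $\exp(-S^cP)$, then
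\[
\deg_HA\le S^{c\dim A}\,P^{-\codim W}.
\]
\end{theorem}

\subsection{An interpolation lemma}
Let $A$ be a complex abelian variety of dimension $q$, let $W\subset t_A$ be a subspace, and let $P$ be a positive integer. Choose coordinates $z_i$ on $t_A$ such that $W$ is defined by $z_i=0$ for $i>\dim W$. Give $z_i$ the weight $\nu_i=1$ if $i\le\dim W$, and the weight $\nu_i=P$ otherwise. For a section $s$ of a line bundle, $\ord_as$ is the least weight of a monomial in the Taylor expansion of $s$ at $a$. For an abelian subvariety $Y$, we write $\kappa(Y)$ for the codimension of $W\cap t_Y$ in $t_Y$.

\begin{lemma}\label{lem:interp}
Let $L$ be ample, and let $M\ge qP$ be a multiple of $P$. Suppose that
\[
h^0(Y,L)>(8qM)^{\dim Y}P^{-\kappa(Y)}
\]
for all nonzero abelian subvarieties $Y$ of $A$. Then the Taylor coefficients of weight at most $M$ at the origin of a section of $L$ can be prescribed arbitrarily.
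\end{lemma}
\begin{proof}
For an irreducible curve $\Gamma$ through $0$, let $\mu(\Gamma)$ be the sum, over the branches of $\Gamma$ at $0$, of $\min_i(\text{order of }z_i)/\nu_i$. A germ of weighted order at least $\tau$ vanishes on these branches to total order at least $\tau\mu(\Gamma)$. We claim that
\begin{equation}\label{eq:curve}
L\cdot\Gamma\ge4M\mu(\Gamma).
\end{equation}
Suppose not. Let $Y$ be the abelian subvariety generated by $\Gamma$ and let $r=\dim Y$, so that $Y$ is the sum of $r$ copies of $\Gamma$. We work on $Y$ with the weights defined by $W\cap t_Y$. This does not decrease $\mu(\Gamma)$, because a linear form on $t_Y$ that vanishes on $W\cap t_Y$ extends to one that vanishes on $W$. At most $(8qM)^rP^{-\kappa(Y)}$ monomials have weight at most $4Mr$, so there is a nonzero $s\in H^0(Y,L)$ with $\ord_0s>4Mr$.

Let $a\in Y$, and let $\tau$ be the minimum of the order of $s$ on $a+\Gamma$. Some derivative $\partial^\alpha s$ of weight $\tau$ does not vanish identically on $a+\Gamma$, while all derivatives of smaller weight do. By the Leibniz rule, $\partial^\alpha s$ defines a nonzero section of $L$ on this curve. Its weighted order at $a$ is at least $\ord_as-\tau$, so $L\cdot\Gamma\ge(\ord_as-\tau)\mu(\Gamma)$. Thus $\tau>\ord_as-4M$. Applying this $r$ times shows that $s$ vanishes at every point of $Y$. This contradiction proves \eqref{eq:curve}.

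Let $\mathfrak a$ be the ideal, cosupported at $0$, generated by the $z_i^{2M/\nu_i}$. It has finite colength, so it is algebraic. Let $\pi:A'\to A$ be a log resolution, with $\mathfrak a\mathcal O_{A'}=\mathcal O(-Z)$. The strict transform of $\Gamma$ has intersection number $2M\mu(\Gamma)$ with $Z$, and $-Z$ is nef on contracted curves. By \eqref{eq:curve}, $\pi^*L-2Z$ is nef, so $\pi^*L-Z$ is nef and big. As $A$ has trivial canonical bundle, Kawamata--Viehweg vanishing gives $H^1(A,L\otimes\mathcal J(\mathfrak a))=0$, where $\mathcal J(\mathfrak a)$ is the multiplier ideal. By Howald's formula \cite[\S9.3]{Laz}, this ideal is generated by the $z^\alpha$ with $\sum(\alpha_i+1)\nu_i>2M$. All these monomials have weight greater than $M$, and the lemma follows.
\end{proof}

\subsection{Proof of theorem \ref{thm:periods}}
Put $S_1=S^{c_1}$, $k=\lceil S_1^{c_2}\rceil$ and $T=k^2$, for absolute constants $c_1,c_2$ to be chosen in this order. Replacing $S$ by a fixed power, we may assume that $S$ is large and that $T\le e^S$. The implied constants below do not depend on $c_2$. For an abelian subvariety $Y$ of $A_{\Kb}$ set
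\[
\varphi(Y)=\log\deg_HY-\dim Y\cdot\log(8ST)+\kappa(Y)\log P.
\]
It suffices to assume that $u$ is within $e^{-2TP}$ of $W\otimes\CC$ and that $\varphi(A)>0$, and to derive a contradiction.

\paragraph{Passing to a quotient.} Only finitely many $Y$ satisfy $\varphi(Y)\le\varphi(0)=0$. Both $\log\deg_H$ and $\kappa$ are submodular, so the sum of two subvarieties that minimize $\varphi$ also minimizes it. Hence there is a largest minimizer $Y_0$, and it is defined over $K$. We have $Y_0\ne A$ and $\deg_HY_0\le(8Se^S)^S$. By lemma \ref{lem:bounded}, the quotient $\overline A=A/Y_0$ is $S_1$-bounded for suitable $c_1$. Let $q$ be its dimension and let $\overline W$ be the image of $W$. The function $\varphi$ attached to $(\overline A,\overline W)$ satisfies
\begin{equation}\label{eq:positive}
\varphi(Y/Y_0)=\varphi(Y)-\varphi(Y_0)>0\qquad\text{for }Y\supsetneq Y_0.
\end{equation}
Since $u$ is dense, its image is a nonzero period of $\overline A$. Multiplying it by an integer at most $e^{S_1}$, we get a period $\overline u$ with $\frac12\le\|\overline u\|\le1$. Its orthogonal projection $w$ on $\overline W\otimes\CC$ satisfies $\|\overline u-w\|\le e^{S_1-2TP}$ and $\frac14\le\|w\|\le1$.

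For $c_1$ large enough, there is a multiple $m\le e^{S_1}$ of $4q^2P$ such that $mH$ is the Riemann form of a symmetric line bundle $L$ on $\overline A$, over a finite extension of $K$. Put $M=mT$. Choose a basis $(\partial_i)$ of $S_1$-bounded vectors of $t_{\overline A}$ that begins with a basis of $\overline W$. By \eqref{eq:positive}, lemma \ref{lem:interp} applies.

\paragraph{The slope inequality.} Let $\mathcal E=H^0(\overline A,L)$, and let $\mathcal E_\tau$ be the subspace of sections with $\ord_0s\ge\tau$. Let $\Delta$ be the set of exponents $\alpha$ of weight at most $M$. For $\tau\le M$, let $\psi_\tau$ be the map that sends an element of $\mathcal E_\tau/\mathcal E_{\tau+1}$ to its coefficients $c_\alpha$ of weight $\tau$. It does not depend on the trivialization, and it is bijective by lemma \ref{lem:interp}. A quotient of a semistable bundle has slope at least that of the bundle, so theorem \ref{thm:bost} gives
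\begin{equation}\label{eq:slope}
-S_1^{O(1)}\le\frac{\widehat{\deg}(\mathcal E/\mathcal E_{M+1})}{\#\Delta}=\frac1{\#\Delta}\sum_vn_v\sum_{\tau\le M}\log\|\det\psi_\tau\|_v.
\end{equation}
By lemma \ref{lem:taylor}, the finite places contribute at most $\log M!\le MS_1^{O(1)}$. At an infinite place, Hadamard's inequality bounds $\|\det\psi_\tau\|_v$ by the product of the norms of the linear forms $c_\alpha$ on $\mathcal E_\tau$. Each of these norms is at most $\exp(MS_1^{O(1)})$.

\paragraph{Extrapolation.} We improve this bound at the places above the given embedding of $K$. Write $w=\sum w_i\partial_i$, renumbering the basis of $\overline W$ so that $|w_1|$ is maximal. Then $\bigl|\log|w_1|\bigr|\le S_1^{O(1)}$. Replace $\partial_1$ by $w/w_1$. This change of coordinates is unipotent and preserves weights, so it does not affect $\det\psi_\tau$. The bounds just used remain valid, and the polydisc of radius $r_0=e^{-3S_1}$ lies in the unit ball.

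Let $\alpha$ have weight $\tau\le M$, and let $s\in\mathcal E_\tau$ have norm $1$ and theta function $\vartheta$. Put
\[
\alpha'=(0,\alpha_2,\dots,\alpha_q),\qquad\vartheta_1=\partial^{\alpha'}\vartheta/\alpha'!,\qquad f(\zeta)=\vartheta_1(\zeta w).
\]
The coefficient of $\zeta^{\alpha_1}$ in $f$ is $w_1^{\alpha_1}c_\alpha$. Since $mk^2=M$, Cauchy's inequality bounds $|\vartheta_1|$ on the ball of radius $4k+1$ by a number $\Xi=\exp(MS_1^{O(1)})$.

The function $\vartheta$ has order at least $\tau$ at every period, so $\vartheta_1$ has order at least $\alpha_1$ there. Put $\rho=e^{-T}$. For $1\le j\le k$, the Schwarz lemma along the curves $(t^{\nu_i}z_i)_i$ gives
\[
|\vartheta_1(j\overline u+z)|\le\Xi\rho^{\alpha_1}\qquad\text{if }|z_i|\le r_0\rho^{\nu_i}\text{ for all }i.
\]
If $|\zeta-j|=\rho^2$ and $c_2$ is large, the vector $z=(\zeta-j)w+j(w-\overline u)$ satisfies this condition. Indeed its first term involves only $z_1$, and its second term has coordinates at most $k\exp(S_1^{O(1)})\rho^{2P}$. Hence $|f|\le\Xi\rho^{\alpha_1}$ on these $k$ small circles.

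Consider the Blaschke product
\[
B(\zeta)=\prod_{j=1}^k\frac{4k(\zeta-j)}{16k^2-j\zeta}.
\]
It has modulus $1$ on $|\zeta|=4k$, modulus at least $\rho^2(16k)^{-k}\ge\rho^3$ on the small circles, and modulus at most $2^{-k}$ on $|\zeta|=\frac12$. The maximum principle gives $|f|\le\Xi|B|^{\alpha_1/3}$ on the large disc with the small discs removed. Therefore $|c_\alpha|\le\Xi(2/|w_1|)^{\alpha_1}2^{-k\alpha_1/3}$, and
\begin{equation}\label{eq:gain}
\log|c_\alpha|\le MS_1^{O(1)}-\frac{kM}{20q}\qquad\text{if }\alpha_1\ge\frac M{4q}.
\end{equation}

\paragraph{Conclusion.} The number of exponents of weight at most $X$ lies between $X^q/(q!\prod\nu_i)$ and $(X+qP)^q/(q!\prod\nu_i)$. As $qP\le M/4q$, the proportion of $\alpha\in\Delta$ with $\alpha_1\ge M/4q$ is at least $\bigl(\frac{4q-1}{4q+1}\bigr)^q\ge\frac12$. The places at which \eqref{eq:gain} holds have total weight at least $1/[K:\Q]$. So \eqref{eq:slope} gives
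\[
-S_1^{O(1)}\le M\left(S_1^{O(1)}-\frac k{40S^2}\right),
\]
which is false for $c_2$ large enough.\qed

\subsection{Consequences for endomorphisms}\label{sect:conseq}
In this subsection $K'$ is either $K$ or $K(J[3])$. By lemma \ref{lem:jac}, $J$ is $n^{O(g^2)}$-bounded over $K'$. The two propositions below are versions of results of \cite{MW1,MW2}; we need their dependence on $g$.

Let $e$ be a nonzero central idempotent of $\End^0_{K'}(J)$, and put $\Lambda_e=\Lambda\cap e\Lambda_\Q$. The abelian variety $\Hom(\Lambda_e,J)$ is a power of $J$. Let $G_e$ be the identity component of its subgroup of $\End_{K'}(J)$-linear maps. This is an abelian variety over $K'$, whose period lattice is the commutant of $\End_{K'}(J)$ in $\End(\Lambda_e)$.

\begin{lemma}\label{lem:dense}
The identity of $\Lambda_e$ is a dense period $u_e$ of $G_e$.
\end{lemma}
\begin{proof}
Otherwise some $K'$-homomorphism $\Hom(\Lambda_e,J)\to J$ kills $u_e$ but not $G_e$. It has the form $f\mapsto\sum\phi_if(\lambda_i)$, with $\phi_i\in\End_{K'}(J)$ and $\lambda_i\in\Lambda_e$, and it kills $u_e$ exactly when $\sum\phi_i\lambda_i=0$. But for $f\in G_e$ its value is $f(\sum\phi_i\lambda_i)$.
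\end{proof}

\begin{proposition}\label{prop:size}
The ring $\End_{K'}(J)$ has a $\Z$-basis of matrices with entries at most $n^{g^{O(1)}}$.
\end{proposition}
\begin{proof}
Give $\Hom(\Lambda,J)=J^{2g}$ the product polarization, and let $X=\log\deg G_1$. We have $\|u_1\|\le n^{O(1)}$. Divide the polarization by $\lceil\|u_1\|^2\rceil$ and apply theorem \ref{thm:periods} to $G_1$, with $W=t_{G_1}$. By lemma \ref{lem:bounded} we get $X\le O(g^2)\log(n^{O(g^2)}+X)$, whence $X\le g^{O(1)}\log n$. By Minkowski's second theorem, the commutant of $\End_{K'}(J)$ is spanned by integer matrices with entries at most $n^{g^{O(1)}}$. By the double centralizer theorem, $\End_{K'}(J)$ consists of the integer matrices that commute with these. We conclude by Cramer's rule.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $A$ be $J$ or $J^2$, and let $U\subset\Lambda_A$ be the kernel of an integer matrix $\pi$ with entries at most $B\ge1$. Let $U_0$ be the largest sublattice of $U$ that is the period lattice of an abelian subvariety over $K'$. Consider the primes $\ell$ for which $U/\ell U$ contains a $\Gal(\Kb/K')$-stable subgroup not contained in $U_0/\ell U_0$. Their product is at most $(nB)^{g^{O(1)}}$.
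\end{proposition}
\begin{proof}
Let $N$ be a product of distinct such primes. Let $\Lambda'$, with $N\Lambda_A\subset\Lambda'\subset U+N\Lambda_A$, be the inverse image of the sum of the corresponding subgroups of $A[N]$. It is the period lattice of an abelian variety $A'$ with a $K'$-isogeny to $A$. Composing this isogeny with the one from theorem \ref{thm:isogeny}, we get $\phi\in\End_{K'}(A)$ and a positive integer $b\le n^{g^{O(1)}}$ with $b\Lambda'\subset\phi(\Lambda_A)\subset\Lambda'$.

Consider the map $\phi'\mapsto\pi\phi'$ from $\End_{K'}(A)$ to integer matrices. By proposition \ref{prop:size}, the torsion of its cokernel is killed by a positive integer $b'\le(nB)^{g^{O(1)}}$. Since $\pi\phi$ is divisible by $N$, we can write $b'\phi=N\phi_1+\phi_0$, where $\phi_0,\phi_1$ are endomorphisms and $\pi\phi_0=0$. Then $\phi_0(\Lambda_A)\subset U_0$, so $bb'\Lambda'\subset U_0+N\Lambda_A$. Every prime factor of $N$ therefore divides $bb'$.
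\end{proof}

\section{Computing the Galois action on torsion points}\label{sect:torsion}

Let $\ell$ be a prime and let $a\in\Lambda/\ell\Lambda=J[\ell]$. A \emph{Kummer function} for $a$ is a function $f$ on $C$ with $\dv f=\ell\DD$, where $\DD$ represents $a$. By the reciprocity law behind Abel's theorem, the winding number of $f$ along a loop $\gamma$ is congruent modulo $\ell$ to the intersection number $a\cdot\gamma$, up to a universal sign.

Suppose that $f$ has coefficients in a number field containing $K$. To compute its winding numbers, move the grid slightly to avoid $\DD$, and triangulate the lifted grid according to the signs of $\operatorname{Re}f$ and $\operatorname{Im}f$. This is a problem in boundedly many variables. Doing the same for the conjugates of $f$ over $K$ gives the Galois orbit of $a$. So it remains to find Kummer functions.

\subsection{Curves of bounded degree}

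\begin{proposition}\label{prop:kummer}
If $d$ and $[K:\Q]$ are bounded, Kummer functions for all points of $J[\ell]$ can be computed in time $\ell^{O(1)}n^{1+\epsilon}$.
\end{proposition}
\begin{proof}
Consider the $d^2$-tuples of distinct points $P_i$, with $x(P_i)\in\CC\setminus\Sigma$, such that some nonzero $f\in H^0(C,\ell d\infty)$ vanishes to order $\ell$ at every $P_i$. Such an $f$ is a Kummer function for the class of $\sum P_i-d\infty$. This class lies in the finite set $J[\ell]$, so it is locally constant on the set of tuples. Every point of $J[\ell]$ occurs, because divisors of degree $d^2\ge2g+1$ are very ample.

The existence of $f$ means that $\det(\overline{\mathcal M}^{\,t}\mathcal M)=0$, where $\mathcal M$ is the matrix of the derivatives of order less than $\ell$ of the functions $x^jb_i$ at the chosen points. The tuples thus form a semialgebraic set in boundedly many variables. It is defined by polynomials of degree $\ell^{O(1)}$ with coefficients of $\ell^{O(1)}n$ bits. We take an algebraic point in each connected component and solve the linear system for $f$.
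\end{proof}

\subsection{Points with a small orbit}

\begin{proposition}\label{prop:orbit}
Given $a\in\Lambda/\ell\Lambda$ and an integer $\Omega$, one can decide in time $(n\ell\Omega)^{O(1)}$ whether the Galois orbit of $a$ has at most $\Omega$ elements. If it does, one can compute the orbit and a Kummer function for $a$ within the same time.
\end{proposition}
\begin{proof}
Fix a point $P_0$ above a moderate integer $x_0$ well outside the grid, and put $\xi=x-x_0$. Let $\DD$ be a complex divisor that represents $a$ and avoids $P_0$, and let $f$ be its Kummer function with $f(P_0)=1$. For an integer $m=n^{O(1)}$ to be fixed below, put
\[
V=f^{1/\ell}\cdot H^0(C,m\infty+\DD)\subset\CC[[\xi]].
\]
This space does not depend on $\DD$, so it is defined over $K(P_0,a)$. The $\ell$-th power of any nonzero element of $V$ is a Kummer function for $a$, and it lies in $H^0(C,\ell m\infty)$. We truncate series after $k=\ell md+1$ terms, which is enough to determine such a function. We bound the height of $V\subset\CC^k$, and then approximate $V$ numerically.

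\emph{The height of $V$.} Embed $C$ in $J$ by sending $P_0$ to $0$. Let $s_0$ be a section defining a symmetric theta divisor. Choose a torsion point $b$ such that $s_0$ vanishes at neither $b$ nor $b+a$. The $\ell$-th powers $s_1,s_2$ of the translates of $s_0$ by these two points are sections of the same line bundle. One of $s_1/s_2$ and $s_2/s_1$ restricts on $C$ to a Kummer function $f$ for $a$, of degree at most $g\ell$.

Put $\rho_{i,v}=\sup\|s_i\|_v/\|s_i(0)\|_v\ge1$. A translate of a canonical metric is a constant multiple of a canonical metric, and torsion points have N\'eron--Tate height zero. So theorem \ref{thm:bost} and lemma \ref{lem:taylor} give
\[
\sum_vn_v\log\rho_{i,v}=\ell\sum_vn_v\log\sup\|s_0\|_v\le\ell n^{O(1)}.
\]
By lemma \ref{lem:taylor}, the vector of Taylor coefficients of degree at most $j$ of $(s_1/s_2)^{\pm1}$, normalized to take the value $1$ at the origin, has height $(n\ell j)^{O(1)}$. Substituting the expansions of the abelian integrals at $P_0$ gives the same bound for $f$.

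The function $f$ satisfies a relation $p(x)f=h$, with $p\neq0$ of degree at most $g\ell$ and $h\in H^0(C,2g\ell\infty)$. This relation is linear in $(p,h)$ and can be tested on $O(g\ell d)$ Taylor coefficients. So we can take $p$ and $h$ of height $(n\ell)^{O(1)}$, and the zeros and poles of $f$ have height $(n\ell)^{O(1)}$. By \S\ref{sect:tools}, the Pl\"ucker point of $V$ has height $(n\ell)^{O(1)}$.

\emph{A numerical divisor.} Let $\omega$ be a regular differential of norm $1$. The number $\|\omega\|^2$ is a cup product, and can be computed from the integrals of $\omega$ along the edges of the lifted grid. One of these integrals therefore has modulus at least $n^{-O(1)}$. Choose a sufficiently fine net of $r=n^{O(1)}$ points $P_j$ on the lifted grid, put $\lambda_j=\lambda(x(P_j))$, and arrange that $|x(P_i)-x(P_j)|\ge n^{-O(1)}\lambda_j$ for $i\ne j$. By \eqref{eq:grid} and Cauchy's inequality, we then have $\max_j\lambda_j|(\omega/dx)(P_j)|\ge n^{-O(1)}$ for all such $\omega$.

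For $|\zeta_j|\le\frac12$, let $Q_j$ be the point on the sheet of $P_j$ with $x(Q_j)=x(P_j)+\lambda_j\zeta_j$. The holomorphic map $\Phi(\zeta)=\sum_j\int_{P_j}^{Q_j}\in t_J\otimes\CC$ is bounded by $n^{O(1)}$. We have just shown that its differential at $0$ has a right inverse of norm $n^{O(1)}$. Lift $a$ to $\tilde a\in\Lambda$ with coordinates in $[0,\ell)$, so that $\|\tilde a/\ell\|\le n^{O(1)}$. For a large enough integer $N=n^{O(1)}$, Newton's method along this right inverse solves $\Phi(\zeta)=\tilde a/(\ell N)$, in time polynomial in $n$ and the precision. We take $N$ so large that the $x(Q_j)$ remain separated. The divisor $\DD=N\sum(Q_j-P_j)$ represents $a$. We now fix $m=Nrd$.

\emph{Approximating $V$.} For this divisor, $df/(\ell f)$ is the differential with simple poles, residue divisor $\DD$ and purely imaginary periods. Let $(b_i^*)$ be the basis dual to $(b_i)$ for the trace, and put
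\[
\eta_Q=\sum_ib_i(Q)\,b_i^*\,\frac{dx}{x-x(Q)}.
\]
The only poles of $\eta_{Q_j}-\eta_{P_j}$ are simple poles at $Q_j$ and $P_j$, with residues $1$ and $-1$. We integrate $N\sum(\eta_{Q_j}-\eta_{P_j})$ numerically along the $\gamma_i$, deformed to avoid the poles, and we subtract the regular differential that cancels the real parts of the periods. Integrating and exponentiating at $P_0$ gives the series $f^{1/\ell}$.

The elements of $H^0(C,m\infty+\DD)$ are the functions $h/\prod_j(x-x(Q_j))^N$, where $h\in H^0(C,(m+Nr)\infty)$ vanishes to order $N$ at the $P_j$ and at the points other than $Q_j$ above $x(Q_j)$. These $rd$ points of the plane are at mutual distance at least $\exp(-n^{O(1)})$. Hermite interpolation by polynomials in $x,y$ of degree less than $Nrd$ shows that the map from $h$ to its jets at these points is onto, with a right inverse of norm $\exp(n^{O(1)})$. Its kernel can thus be computed with a loss of $n^{O(1)}$ bits. The map from $h$ to its truncated series at $P_0$ is injective and given by an algebraic matrix of degree and height $(n\ell)^{O(1)}$. Altogether we obtain an orthonormal basis of $V$ with a loss of $(n\ell)^{O(1)}$ bits.

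\emph{Recognition.} By pivoting, select $\dim V$ coordinates whose minor in this basis has modulus at least $\exp(-(n\ell)^{O(1)})$. The element of $V$ on which they take the values $1,0,\dots,0$ has height $(n\ell)^{O(1)}$ and is defined over $K(P_0,a)$. If the orbit of $a$ has at most $\Omega$ elements, this field has degree at most $d\Omega[K:\Q]$. We can then recover the element exactly, and its $\ell$-th power determines a function in $H^0(C,\ell m\infty)$. We check exactly that this is a Kummer function for $a$, and compute the orbit. If any of these steps fails, the orbit has more than $\Omega$ elements.
\end{proof}

\begin{corollary}\label{cor:image}
The image of $\Gal(\Kb/K)$ in $\operatorname{Aut}(\Lambda/3\Lambda)\times\operatorname{Aut}(\Lambda/\ell\Lambda)$ can be computed in time $\ell^{O(g^2)}n^{O(1)}$. If $d$ and $[K:\Q]$ are bounded, it can be computed in time $\ell^{O(1)}n^{1+\epsilon}$.
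\end{corollary}
\begin{proof}
Take Kummer functions for bases of $J[3]$ and of $J[\ell]$, form the compositum of their fields, and run through its $K$-embeddings in $\CC$. With proposition \ref{prop:orbit}, the compositum lies in $K(P_0,J[3\ell])$. With proposition \ref{prop:kummer}, it has degree $\ell^{O(1)}$ and all data have $\ell^{O(1)}n$ bits.
\end{proof}

\section{$\End_{\Kb}(J)$ can be determined in almost linear time}\label{sect:ring}

All endomorphisms of $J$ are defined over $K'=K(J[3])$ \cite[Theorem 2.4]{Sil}. By proposition \ref{prop:size}, the ring $\End_{\Kb}(J)$ has a $\Z$-basis of matrices of length at most $B=n^{g^{O(1)}}$. Let $c$ be a sufficiently large absolute constant.

\begin{algorithm}\label{algo:ring}
Let $N$ be the product of the primes $\ell\le g^c\log n$.
\begin{enumerate}
\item For each $\ell\mid N$, compute the group of corollary \ref{cor:image}. Its elements with trivial first component give the image of $\Gal(\Kb/K')$ in $\operatorname{Aut}(\Lambda/\ell\Lambda)$.
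\item Compute the lattice $\mathcal L$ of the $R\in\End(\Lambda)$ that commute with this image modulo $\ell$ for all $\ell\mid N$.
\item Output the short vectors $R_1,\dots,R_s$ of $\mathcal L$ for $B$.
\item For each $\sigma\in\Gal(K'/K)$ and each $i$, output the matrix with entries in $(-N/2,N/2]$ that is congruent to $\sigma R_i\sigma^{-1}$ modulo every $\ell\mid N$. Here $\sigma$ acts on $\Lambda/\ell\Lambda$ through any lift.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of theorem \ref{thm:ring}]
The lattice $\mathcal L$ contains $\End_{\Kb}(J)$. By the choice of $B$, so does the group generated by the $R_i$.

Conversely, let $U\subset\Lambda^2$ be the graph of $R_i$. It is the kernel of a matrix with entries at most $2^{4g^2}B$, and $U/\ell U$ is stable under $\Gal(\Kb/K')$ for all $\ell\mid N$. For $c$ large, Chebyshev's estimate shows that $N$ exceeds the bound of proposition \ref{prop:stable}. Hence $U=U_0$. So $U$ is the period lattice of an abelian subvariety of $J^2$, and $R_i$ is an endomorphism. The $R_i$ therefore form a basis of $\End_{\Kb}(J)$.

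Galois conjugation preserves $\tr(RR^\dagger)$, where $\dagger$ is the Rosati involution. The conjugates of $R_i$ thus have entries at most $n^{O(g^2)}B<N/2$, and step 4 is correct.

By corollary \ref{cor:image}, step 1 takes time $(g\log n)^{O(g^2)}n^{O(1)}$. This is $g^{O(g^2)}n^{O(1)}$, because $(\log n)^j\le j!\,n$. If $d$ and $[K:\Q]$ are bounded, step 1 takes time $n^{1+\epsilon}(\log n)^{O(1)}$. The other steps involve only integers of $g^{O(1)}\log n$ bits, and fit within the same bounds.
\end{proof}

\section{Determining $\End^0_K(J)$ in large genus}\label{sect:algebra}

From now on $D=\End^0_K(J)$. For a subalgebra $E$ of $\End(\Lambda_\Q)$, we write $E'$ for its commutant. Elements of $\End(\Lambda_\Q)$ and $K$-linear endomorphisms of $t_J$ both act on $\Lambda_\R=t_J\otimes\CC$, and we compare them as real-linear maps.

\subsection{Approximate endomorphisms}

\begin{proposition}\label{prop:approx}
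Let $\varepsilon\le\exp(-n^c)$, for a sufficiently large constant $c$. In time $(\log1/\varepsilon)^{O(1)}$ one can compute a semisimple algebra $E$ with $D\subset E\subset\End(\Lambda_\Q)$, a moderate basis $(R_i)$ of $E$, and moderate $K$-linear endomorphisms $M_i$ of $t_J$, such that
\[
\|R_i-M_i\|\le\varepsilon\exp(n^{O(1)}).
\]
The implied constants do not depend on $\varepsilon$.
\end{proposition}
\begin{proof}
Let $\phi$ belong to the basis of proposition \ref{prop:size}. At every embedding, $\phi$ and $\phi^\dagger$ have operator norm at most $\tr(\phi\phi^\dagger)^{1/2}$. By lemma \ref{lem:bounded}, their matrices on $t_J$ are moderate. After multiplying $\phi$ by a moderate integer, these matrices have entries in $\Z[\theta]$.

Consider the lattice of triples $(R,M,M^*)\in\End(\Lambda)\times\operatorname{M}_g(\Z[\theta])^2$. Extend $\dagger$ to $\End(\Lambda)$ as the adjoint for the intersection form. Measure a triple by its integer coordinates, together with $\varepsilon^{-1}(R-M)$ and $\varepsilon^{-1}(R^\dagger-M^*)$, computed from a sufficiently accurate period matrix. The triples coming from the above endomorphisms have length at most some $B=\exp(n^{O(1)})$.

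Take the short vectors for $B$, and let $E$ be the algebra generated by their components $R$ and the adjoints $R^\dagger$. It contains $D$, and it has a basis $(R_i)$ of words of length at most $4g^2$ in the generators. We let $M_i$ be the corresponding words in the $M$ and $M^*$.

On complex-linear maps, $\dagger$ is the adjoint for $H$. The $R_i$ are moderate and close to complex-linear maps, so for $c$ large the form $\tr(RR^\dagger)$ is positive definite on $E$. Since $E$ is stable under $\dagger$, it is semisimple.
\end{proof}

\subsection{Comparison with the true endomorphisms}
We have $E'\subset D'$. We cannot show that equality holds, but we can show that it nearly does.

\begin{proposition}\label{prop:compare}
Let $\frac1{4g}\le\delta\le\frac14$ and $\varepsilon=\exp(-n^{c/\delta})$, for a sufficiently large constant $c$. Then $\dim eE'\ge(1-\delta)\dim eD'$ for every central idempotent $e$ of $D$.
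\end{proposition}
\begin{proof}
We may assume $e\ne0$, and we use the notation of \S\ref{sect:conseq} with $K'=K$. The idempotent $e$ is determined by the integers $\tr(e\phi)$, where $\phi$ runs through the basis of proposition \ref{prop:size}. These are sums of eigenvalues of $\phi$, so $e$ is moderate, both on $\Lambda_\Q$ and on $t_J$. Hence $\Lambda_e$ and the period lattice $\mathcal O$ of $G_e$ have moderate bases.

Choose a moderate rational quadratic form $\beta$ on $\Lambda_e$ with $\frac12\operatorname{Re}H\le\beta\le\operatorname{Re}H$. Give $\Hom(\Lambda_e,J)$ the rational polarization $H_e=\frac1{4g}H\otimes\beta^{-1}$. By lemmas \ref{lem:jac} and \ref{lem:bounded}, $(G_e,H_e)$ is $n^{O(1)}$-bounded. On $\mathcal O\otimes\R$, the form $4gH_e$ lies between the Hilbert--Schmidt form and twice that form. In particular $\|u_e\|\le1$.

The ring $\mathcal O$ is an order in the semisimple algebra $eD'$, so its trace form has nonzero integral determinant. Now $\tr(XY)$ is the Hilbert--Schmidt product of $X$ with the transpose of $Y$, and transposition is an isometry. By Cauchy--Schwarz, the Hilbert--Schmidt covolume of $\mathcal O$ is at least $1$. Therefore
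\begin{equation}\label{eq:covol}
\deg_{H_e}G_e\ge(4g)^{-\dim G_e}.
\end{equation}

Consider the two linear systems
\[
f\circ eR_i=eM_i\circ f\quad\text{for all }i,\qquad\qquad f\circ eR_i=eR_i\circ f\quad\text{for all }i,
\]
in the unknown $f\in t_{G_e}\otimes\CC=\mathcal O\otimes\R$. The first is a moderate system over $K$, so it defines an $n^{O(1)}$-bounded subspace $W\subset t_{G_e}$. The second is a moderate system over $\Q$. By the double centralizer theorem its solution space is $eE'\otimes\R$, which contains $u_e$.

By Liouville's inequality, the nonzero singular values of both systems are at least $\exp(-n^{O(1)})$, whereas the systems differ by at most $\varepsilon\exp(n^{O(1)})$. They therefore have the same rank, so $2\dim W=\dim eE'$. Moreover, $u_e$ lies within $\varepsilon\exp(n^{O(1)})$ of $W\otimes\CC$.

For $c$ large, we can apply theorem \ref{thm:periods} with $S=n^{O(1)}$ and $P=\lceil(4gS^{c_0})^{1/\delta}\rceil$, where $c_0$ is the constant of that theorem. Together with \eqref{eq:covol}, it gives $P^{\codim W}\le(4gS^{c_0})^{\dim G_e}$. Hence $\codim W\le\delta\dim G_e$. As $2\dim G_e=\dim eD'$, this is the claim.
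\end{proof}

Write $\Lambda_\Q=\bigoplus V^{r_V}$, where $V$ runs through the simple $D'$-modules, and put $\Delta_V=\End_{D'}(V)$. Then $D\cong\prod\operatorname{M}_{r_V}(\Delta_V)$.

\begin{corollary}\label{cor:structure}
In the situation of proposition \ref{prop:compare}, each $V$ decomposes over $E'$ as $V_0\oplus V_1$, where $V_0$ is simple, $\End_{E'}(V_0)=\Delta_V$ and $\dim V_1\le\delta\dim V$. Both summands are stable under $\Delta_V$. The modules $V_0$ attached to different $V$ are not isomorphic.
\end{corollary}
\begin{proof}
Let $X$ run through the $E'$-isotypic components of $V$; these are stable under $\Delta_V$. Put $p_X=\dim X/\dim V$, and let $i_X$ be the dimension of $\End_{E'}(X)$ over $\Delta_V$. The double centralizer theorem and the proposition, applied to the idempotent $e$ attached to $V$, give
\[
\sum_X\frac{p_X^2}{i_X}=\frac{\dim eE'}{\dim eD'}\ge1-\delta.
\]
Since $\sum p_X=1$, some $X$ has $p_X/i_X\ge1-\delta$, and hence $i_X=1$. This component is $V_0$.

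Suppose that two different $V$ gave isomorphic modules $V_0$, and let $e$ be the sum of their idempotents. Then $\dim eE'\le(\frac12+\delta^2)\dim eD'$, contradicting the proposition.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:algebra} for isotypic $J$]
Take $\delta=\frac14$, so that $E$ is computed in time $n^{O(1)}$. Here $\Lambda_\Q=V^r$. By corollary \ref{cor:structure}, $V_0^r$ is the only $E'$-isotypic component of dimension greater than $g$. The simple factor of $E$ that acts on it is $\End_{E'}(V_0^r)=\operatorname{M}_r(\Delta_V)\cong D$. We output this factor.
\end{proof}

\subsection{Certifying the small factors}
We now take $\delta=1/(4\sqrt g)$, so that $E$ is computed in time $n^{O(\sqrt g)}$. If a simple factor of $E'$ has dimension $k^2$ over a centre of degree $z$, we call $zk$ its \emph{width}. The width is at most the dimension of the corresponding simple module. We call the factor and this module \emph{narrow} if the width is at most $\sqrt g$.

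Let $U$ be the intersection of $\Lambda$ with the sum of the narrow submodules of $\Lambda_\Q$. It is the kernel of a moderate matrix, which we can compute from $E$ in polynomial time. Let $U_0\subset U$ be as in proposition \ref{prop:stable}, with $K'=K$.

\begin{lemma}\label{lem:split}
We have $U_0=\Lambda\cap e\Lambda_\Q$ for a central idempotent $e$ of $D$, and $U/U_0$ has rank at most $\sqrt g$. Moreover,
\[
eD=\End_{E'}(U_0\otimes\Q),\qquad(1-e)D\cong\End_{E'}\bigl((\Lambda/U)\otimes\Q\bigr).
\]
\end{lemma}
\begin{proof}
The module $\bigoplus V_1^{r_V}$ has dimension at most $2g\delta\le\sqrt g$, so all its constituents are narrow. If $V_0$ is narrow, its dimension over $\Delta_V$ is at most $\sqrt g$. The dimension of $V_1$ over $\Delta_V$ is then at most $\frac\delta{1-\delta}\sqrt g<1$, so $V_1=0$.

Abelian subvarieties over $K$ correspond to $D'$-submodules of $\Lambda_\Q$. Hence $U_0\otimes\Q$ is the sum of the $V^{r_V}$ for which $V_0$ is narrow. Likewise $(U/U_0)\otimes\Q\cong\bigoplus V_1^{r_V}$, and $(\Lambda/U)\otimes\Q$ is the sum of the remaining $V_0^{r_V}$. Now apply corollary \ref{cor:structure}.
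\end{proof}

It remains to find $U_0$. Let $\mathcal R=E'\cap\End(\Lambda)$. We call a prime $\ell$ \emph{good} if it does not divide the determinant of the trace form of $\mathcal R$, which is a moderate nonzero integer. For such $\ell$, the order $\mathcal R\otimes\Z_\ell$ is maximal and $\mathcal R/\ell\mathcal R$ is semisimple.

\begin{lemma}\label{lem:smallorbit}
Let $\ell$ be good, and let $\iota$ be a primitive idempotent of $\mathcal R/\ell\mathcal R$. Every element of $\iota(U_0/\ell U_0)$ has a Galois orbit with at most $\ell^{\sqrt g}$ elements.
\end{lemma}
\begin{proof}
Galois acts on $U_0\otimes\Z_\ell$ and commutes with $eD$. By lemma \ref{lem:split} it acts through the image of $E'\otimes\Q_\ell$, and hence, by maximality, through the image of $\mathcal R\otimes\Z_\ell$. So every $\mathcal R$-submodule of $U_0/\ell U_0$ is Galois stable.

A nonzero element of $\iota(U_0/\ell U_0)$ generates a simple submodule. On it $\mathcal R$ acts through an algebra $\operatorname{M}_j(\mathbb F_{\ell^h})$, which contains an element whose minimal polynomial over $\mathbb F_\ell$ has degree $jh$. On the other hand, every integral element of a narrow factor is killed by a monic integer polynomial of degree at most $\sqrt g$. The submodule therefore has dimension $jh\le\sqrt g$.
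\end{proof}

\begin{algorithm}\label{algo:algebra}
Let $c$ be a sufficiently large absolute constant.
\begin{enumerate}
\item Compute $E$, $\mathcal R$ and $U$.
\item For each good prime $\ell\le n^c$:
\begin{enumerate}
\item Write $1$ as a sum of primitive orthogonal idempotents $\iota$ of $\mathcal R/\ell\mathcal R$, and choose a basis of each space $\iota(U/\ell U)$.
\item Apply proposition \ref{prop:orbit}, with $\Omega=\lfloor\ell^{\sqrt g}\rfloor$, to every vector of these spaces with at most $\sqrt g+1$ nonzero coordinates.
\item Let $U_\ell$ be the span of those orbits found that are contained in $U/\ell U$.
\end{enumerate}
\item Keep the primes for which $\dim U_\ell$ is minimal. Compute the lattice of the elements of $\Lambda$ that reduce into $U_\ell$ for all these primes. Let $U_1$ be generated by its short vectors, for a bound $\exp(n^{O(1)})$ on the lengths of a basis of $U_0$.
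\item Output $\End_{E'}(U_1\otimes\Q)\times\End_{E'}((\Lambda/U)\otimes\Q)$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of theorem \ref{thm:algebra}]
The subspace $\iota(U_0/\ell U_0)$ has codimension at most $\sqrt g$ in $\iota(U/\ell U)$. Its reduced echelon basis therefore consists of vectors with at most $\sqrt g+1$ nonzero coordinates. By lemma \ref{lem:smallorbit}, the space $U_\ell$ contains $U_0/\ell U_0$. It is also Galois stable and contained in $U/\ell U$. By proposition \ref{prop:stable}, it equals $U_0/\ell U_0$ outside a set of primes whose product is $\exp(n^{O(1)})$.

For $c$ large, step 3 thus keeps exactly the primes for which $U_\ell=U_0/\ell U_0$, and their product $N$ is at least $\exp(n^{c-1})$. The lattice computed in that step is $U_0+N\Lambda$. By lemma \ref{lem:split} and the beginning of the proof of proposition \ref{prop:compare}, $U_0$ is the kernel of a moderate integer matrix. So it has a moderate basis, while every vector of $U_0+N\Lambda$ outside $U_0$ has length at least $N\exp(-n^{O(1)})$. It follows that $U_1=U_0$, and by lemma \ref{lem:split} the output is isomorphic to $D$.

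Step 1 takes time $n^{O(\sqrt g)}$. Step 2 makes $n^{O(\sqrt g)}$ calls to proposition \ref{prop:orbit}, each of cost $n^{O(\sqrt g)}$. The remaining steps take polynomial time.
\end{proof}

\begin{remark}\label{rmk:open}
If the algorithm finds $U_0=U$, then all the $V_1$ vanish and $E=D$. In that case it has also computed, with proof, the ring $\End_K(J)=E\cap\End(\Lambda)$. We expect this always to happen, but we cannot prove it. What we cannot exclude is a simple factor of $J$ that is extremely close to containing an abelian subvariety of much smaller dimension $b$. Theorem \ref{thm:periods} rules this out with $n^{O(g/b)}$ bits of precision, while torsion points test the supposed subvariety in time $n^{O(b)}$. The exponent $\sqrt g$ comes from balancing these two costs.
\end{remark}

\end{document}
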